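# The 𝓛-invariant determines a weight two Steinberg newform up to twist

Claude

*Autonomous unpublished manuscript*

We prove that two newforms of weight two which are Steinberg at $p$ and have the same $\mathcal L$-invariant are twists of each other. Hence, for each $p$, the $\mathcal L$-invariant is non-zero for all such forms, of every level, character and coefficient field, with at most one exception up to twist. This applies to Greenberg's invariant of the standard representation in genus one, and of symmetric power lifts in every genus. The proof is a transcendence argument on a Hilbert–Siegel modular variety.

**Contents.** 1. Introduction. 2. Notation on degenerate abelian varieties. 3. Algebraic points on leaves. 4. Lattices. 5. Families of abelian varieties. 6. Non-vanishing of the $\mathcal L$-invariant.

## 1. Introduction

Fix a prime $p$ and embeddings $\overline{\mathbb Q}\subset\overline{\mathbb Q}_p\subset\mathbb C_p$. Normalise $\operatorname{ord}(p)=1$ and $\log(p)=0$.

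The $p$-adic $L$-function of a motive has a trivial zero when an Euler-type factor in its interpolation formula vanishes. The conjectures of Mazur–Tate–Teitelbaum [MTT], Greenberg [Gr] and Benois [Be] then make two predictions. The first is that the leading term is the complex $L$-value multiplied by an $\mathcal L$-invariant. This was proved by Greenberg–Stevens [GS] for weight two forms, and by Rosso [Ro] and Liu–Rosso [LR] for the standard $L$-function of suitable Siegel forms which are Steinberg at $p$. The second is that the $\mathcal L$-invariant is not zero. Without it the formula does not give the order of vanishing, and [Ro] leaves it open, even in genus one.

We study the second prediction. Let $f=\sum a_nq^n\in\overline{\mathbb Q}[[q]]$ be a newform of weight two and character $\chi$. We call $f$ *Steinberg at $p$* if $p$ exactly divides its level and does not divide the conductor of $\chi$. Let $\rho_f$ be its Galois representation over $\overline{\mathbb Q}_p$. Up to an unramified twist, $\rho_f|_{G_{\mathbb Q_p}}$ is an extension of the trivial character by the cyclotomic character. By Kummer theory its class is an element $q_f\in\mathbb Q_p^\times\widehat\otimes\,\overline{\mathbb Q}_p$, with $\operatorname{ord}q_f\ne0$, and
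$$\mathcal L(f)=\log q_f/\operatorname{ord}q_f .$$
Galois conjugate newforms count as different forms.

**Conjecture 1.1.** $\mathcal L(f)\neq0$.

For $f$ with rational coefficients this follows from the theorem of Barré-Sirieix, Diaz, Gramain and Philibert [BDGP]. In general $\mathcal L(f)$ is a linear combination, with algebraic coefficients, of logarithms of the $p$-adic periods of an abelian variety. These periods are expected to be transcendental. So the vanishing of one such combination is excluded neither by the Baker–Brumer theorem nor by the recently announced $p$-adic Schanuel conjecture [OAI], which we do not use.

Let $F_f$ be the field generated by the numbers $a_\ell^2/\chi(\ell)$, for primes $\ell$ not dividing the level. Our main result is the following.

**Theorem 1.2.** *Let $f,f'$ be newforms of weight two, of any levels and characters, which are Steinberg at $p$.*

1. *$\mathcal L(f)=\mathcal L(f')$ if and only if $f'$ is a twist of $f$ by a Dirichlet character.*
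2. *For each $p$, Conjecture 1.1 holds with at most one exception up to twist.*
3. *$\mathbb Q_p(\mathcal L(f))=\mathbb Q_pF_f$. In particular $\mathcal L(f)\ne0$ whenever $F_f\not\subset\mathbb Q_p$.*

The consequences for trivial zeros and for Siegel forms are in §6.1. We deduce Theorem 1.2 from an isogeny theorem, whose notation is explained in §2.

**Theorem 1.3.** *Let $F$ be a totally real field of degree $d$. Let $A,B$ be $d$-dimensional abelian varieties over $\overline{\mathbb Q}$, totally degenerate at $p$, on which $F$ acts up to isogeny. If $\mathcal L_\sigma(A)=\mathcal L_\sigma(B)$ for a single embedding $\sigma:F\to\overline{\mathbb Q}$, then $A$ and $B$ are $F$-linearly isogenous.*

With equality at all embeddings, this is an easy consequence of $p$-adic uniformisation. Two earlier results also isolate one embedding: Hida's theorem on Serre–Tate coordinates in the case of good reduction [Hi], and the theorem of Burungale–Skinner–Wan on logarithms of points [BSW]. The latter uses the analytic subgroup theorem. Our relation is quadratic in the periods of $A$ and $B$, and we proceed differently.

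Suppose that $A$ and $B$ are not isogenous. A Hilbert–Siegel variety for $F$ has an algebraic foliation, along which the $\sigma$-component of the period is constant. For each power $N$ of an auxiliary prime, we construct a Galois-stable set of at least $cN^{100}$ points of this variety. They are isogenous to a fixed power of $A\times B$ and have height $O(\log N)$. The equality of $\mathcal L$-invariants forces them onto $O(N^{99})$ small $p$-adic discs in the leaves. An interpolation determinant shows that points of such small height cannot cluster in this way.

Several ingredients are classical. The points come from the Clifford algebra construction of Kuga–Satake [KS], and play the role that division points have in Baker's method. Interpolation determinants are due to Laurent [La]. Leaves of arithmetic foliations were studied by related methods in [Bos, Ga]. Our interpolation lemma combines the differentiation argument familiar from zero estimates with a regularity bound of the kind proved in [CP].

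We do not prove Conjecture 1.1 in full. The argument compares two forms, so it cannot remove the last possible exception. It also needs abelian varieties, and gives nothing for elliptic modular forms of higher weight or for Siegel forms which do not come from weight two forms.

## 2. Notation on degenerate abelian varieties

We refer to [FC, Chapters II, III] for uniformisation. An abelian variety $A/\overline{\mathbb Q}$ is *totally degenerate* if it has split toric reduction over some finite extension $L\subset\overline{\mathbb Q}_p$ of $\mathbb Q_p$. Then $A=\operatorname{Hom}(X,\mathbb G_m)/\Lambda$ analytically, for lattices $\Lambda,X$ and a period pairing $q:\Lambda\times X\to L^\times$. The pairing $b=\operatorname{ord}\circ q$ is perfect over $\mathbb Q$.

Homomorphisms $A\to A'$ are pairs of maps $\Lambda\to\Lambda'$, $X'\to X$ which are adjoint for the period pairings. Polarisations are maps $\Lambda\to X$ making $q$ symmetric and $b$ positive definite. For every prime $\ell$ there is a functorial exact sequence
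$$0\to\operatorname{Hom}(X,\mathbb Z_\ell(1))\to T_\ell A\to\Lambda\otimes\mathbb Z_\ell\to0,\tag{2.1}$$
whose extension class is the Kummer class of $q$.

Suppose that a number field $E$ of degree $\dim A$ acts on $A$ up to isogeny. Then $\Lambda_{\mathbb Q}$ and $X_{\mathbb Q}$ are lines over $E$. So a non-zero $E$-linear homomorphism between two such varieties is an isogeny, and there is a unique $\mathcal L(A)\in E\otimes L$ with
$$\log q(y,x)=b(\mathcal L(A)y,x).$$
It is invariant under $E$-linear isogeny. For $\sigma:E\to\overline{\mathbb Q}$ we put $\mathcal L_\sigma(A)=(\sigma\otimes1)\mathcal L(A)\in\overline{\mathbb Q}_p$.

If $f$ is Steinberg at $p$, with coefficient field $E\subset\overline{\mathbb Q}$, its abelian variety $A_f$ is totally degenerate. By (2.1), $\mathcal L(f)=\mathcal L_\sigma(A_f)$ for the inclusion $\sigma$.

Now let $F$ be totally real, with ring of integers $\mathcal O$. Let $q:\mathcal O\to L^\times$ be a homomorphism with $\operatorname{ord}q=m\operatorname{Tr}$ for a positive integer $m$. The pairing $(a,a')\mapsto q(aa')$ defines a principally polarised abelian variety $A_q$ with a self-adjoint action of $\mathcal O$.

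**Lemma 2.1.** *Let $A,B,\sigma$ be a counterexample to Theorem 1.3. Up to $F$-linear isogenies, $A=A_q$ and $B=A_{q'}$, where*
$$q'(a)=q(a)\exp\operatorname{Tr}(\delta a),\qquad \delta\in p^2(\mathcal O\otimes\mathcal O_L),\qquad\delta_\sigma=0 .$$
*Moreover $d\geq2$.*

*Proof.* We may assume that $\mathcal O$ acts on $A$. Choose $0\ne y\in\Lambda$, and then $x\in X$ and $m\geq1$ with $b(ay,x)=m\operatorname{Tr}a$ for all $a$. Passing to the sublattices $\mathcal Oy$ and $\mathcal Ox$ shows that $A$ is isogenous to some $A_q$. In the same way $B$ is isogenous to some $A_{q'}$. These varieties are again defined over $\overline{\mathbb Q}$.

Replacing $q$ or $q'$ by a positive power does not change the isogeny class. So we may assume first that $\operatorname{ord}q=\operatorname{ord}q'$, and then that $q'/q$ is as close to $1$ as we wish. Its logarithm is $\operatorname{Tr}(\delta\,\cdot)$ with $\delta=m(\mathcal L(B)-\mathcal L(A))$. Finally $\delta\neq0$, since $A$ and $B$ are not $F$-linearly isogenous, and this forces $d\ge2$. ∎

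## 3. Algebraic points on leaves

This section is independent of the rest of the paper. Let $K\subset\overline{\mathbb Q}$ be a number field and $\overline U\subset\mathbb A^s_K$ a closed subvariety. Let $U\subset\overline U$ be a smooth open subset, whose complement is defined by polynomials $f_1,\dots,f_k$. Let $\mathcal F\subset T_U$ be an involutive subbundle of rank $e\geq1$. Heights are absolute logarithmic Weil heights in $\mathbb A^s$. Fix $c_0>0$ and put
$$\mathcal B=\{P\in U(\mathbb C_p):\ \|P\|\le c_0^{-1},\ \max_i|f_i(P)|\ge c_0\}.$$
A *leaf disc* is an analytic map $\varphi$ from a closed unit polydisc $\mathbb D$ over $\mathbb C_p$ to $U$, which is tangent to $\mathcal F$ and has image in $\mathcal B$.

**Theorem 3.1.** *There are constants $\eta\in p^{\mathbb N}$ and $C>0$ with the following property. Let $\Sigma\subset U(\overline{\mathbb Q})$ be a finite $G_K$-stable set of points of height at most $h$, where $h\geq1$. Suppose that no algebraic curve through a point of $\Sigma$ is everywhere tangent to $\mathcal F$. If a non-empty subset $\Sigma_1\subset\Sigma$ is covered by sets $\varphi_1(\eta\mathbb D),\dots,\varphi_J(\eta\mathbb D)$, for leaf discs $\varphi_j$, then*
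$$\Big(\frac{\#\Sigma_1}{J}\Big)^{1/e}\le C\,\frac{\#\Sigma}{\#\Sigma_1}\,(h+\log\#\Sigma).$$

In this section $c$ and $C$ denote positive constants depending only on the fixed data.

We first simplify the setting. Cover $U$ by finitely many principal open sets $\{g_i\neq0\}$ of $\overline U$, on each of which $e$ of the coordinates have differentials forming a basis of $\mathcal F^\vee$. By the Nullstellensatz, $c\le\max_i|g_i|\le C$ on $\mathcal B$.

For a leaf disc $\varphi$, choose $i$ with $|g_i(\varphi(0))|\ge c$. The series $g_i\circ\varphi$ has Gauss norm at most $C$, so its absolute value is constant on a polydisc of fixed radius about $0$. The discs attached to some one index $i$ cover a fixed proportion of $\Sigma_1$. Keep only these discs and the points of $\Sigma_1$ that they cover. Replace $U$ and $\Sigma$ by their intersections with $\{g_i\ne0\}$, add $1/g_i$ as a coordinate, and rescale the discs and the coordinates. Heights are multiplied by at most a constant. It therefore suffices to treat the following situation.

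* $U$ is closed in $\mathbb A^s$, and $\|P\|\le1$ on all leaf discs.
* $\mathcal F$ is spanned by derivations $\partial_1,\dots,\partial_e$ with $\partial_ix_j=\kappa\delta_{ij}$ for $j\le e$, where $\kappa$ is a non-zero integer.
* The $\partial_i$ are induced by derivations of $\mathcal O_K[x_1,\dots,x_s]$.

The $\partial_i$ commute on $U$, since their brackets lie in $\mathcal F$ and kill $x_1,\dots,x_e$. For $P\in U(\overline{\mathbb Q})$ we get a surjective ring homomorphism
$$j_{P,T}:\overline{\mathbb Q}[x]\to\overline{\mathbb Q}[t_1,\dots,t_e]/(t)^T,\qquad f\mapsto\sum_{|\alpha|<T}\partial^\alpha f(P)\,t^\alpha/\alpha! .$$

### 3.1. An interpolation lemma

**Lemma 3.2.** *Put $T=(2^e(e+1)!+1)\,\#\Sigma$. The map $(j_{P,T})_{P\in\Sigma}$ is surjective on polynomials of degree at most $CT$.*

*Proof.* Let $I_0$ be the space of polynomials of degree $<T$ killed by $j_{P,2T}$ for all $P\in\Sigma$. Its codimension among polynomials of degree $<T$ is at most $\#\Sigma\,(2T)^e$. Let $I_1$ be spanned by fixed generators of the ideal of $U$ and by the $\partial^\alpha f$ with $f\in I_0$ and $|\alpha|<T$. Its elements have degree at most $CT$ and are killed by $j_{P,T}$ for all $P\in\Sigma$.

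We claim that each $P\in\Sigma$ is an isolated zero of $I_1$. Otherwise $I_1$ vanishes on a curve in $U$ through $P$. By hypothesis this curve has a smooth point at which it is not tangent to $\mathcal F$. Let $w(u)$ be a formal parametrisation there, and consider the ring homomorphism
$$f\mapsto\sum_\alpha(\partial^\alpha f)(w(u))\,t^\alpha/\alpha!\ \in\overline{\mathbb Q}[[u,t]]/(u,t)^T .$$
It kills $I_0$. The linear parts of the images of the coordinates span $\langle u,t_1,\dots,t_e\rangle$, so it is surjective on polynomials of degree $<T$. Thus $T^{e+1}/(e+1)!\le\#\Sigma\,(2T)^e$, contrary to the choice of $T$.

Consequently $s$ general elements $F_1,\dots,F_s$ of $I_1$ have every $P\in\Sigma$ as an isolated zero. Let $R_P$ be the local ring of $\overline{\mathbb Q}[x]/(F_1,\dots,F_s)$ at $P$. The map $j_{P,T}$ factors through $R_P$. Write
$$F_i(x)-F_i(y)=\sum_ja_{ij}(x,y)(x_j-y_j),\qquad \beta=\det(a_{ij}),$$
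with $\deg a_{ij}\le CT$. By Cramer's rule each $x_j-y_j$ kills the image of $\beta$ in $R_P\otimes R_{P'}$. If $P\neq P'$, one of these elements is a unit, so that image is zero. If $P=P'$, the image is a non-degenerate tensor, by the duality theorem for zero-dimensional local complete intersections [SS, §3].

So $\beta$ is a non-degenerate tensor in $(\prod R_P)\otimes(\prod R_P)$. Its coefficients as a polynomial in $y$ therefore span $\prod R_P$. They have degree at most $sCT$ in $x$. ∎

### 3.2. The determinant

*Proof of Theorem 3.1.* Let $\rho$ be the number of $\alpha\in\mathbb N^e$ with $|\alpha|<T$, so that $T^e/e!\le\rho\le T^e$. Put $R=\rho\,\#\Sigma$ and $R_1=\rho\,\#\Sigma_1$. By Lemma 3.2 there are $R$ monomials $x^\gamma$ of degree at most $CT$ such that
$$\Delta=\det\big(\partial^\alpha x^\gamma(P)\big)_{(P,\alpha),\gamma}\ne0 .$$
The group $G_K$ permutes the rows, so $\Delta^2\in K^\times$.

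Each $\partial^\alpha x^\gamma$ has coefficients in $\mathcal O_K$ and degree at most $CT$. At an archimedean place, the sum of the absolute values of its coefficients is at most $(CT)^T$. Hence for every place $w$ of $K$, extended to $\overline{\mathbb Q}$,
$$\log|\Delta|_w\le CT\rho\sum_{P\in\Sigma}\log^+\|P\|_w+\epsilon_w\,CRT\log T,\tag{3.1}$$
where $\epsilon_w$ is $1$ for archimedean $w$ and $0$ otherwise. As $\Sigma$ is Galois-stable, the sum of the right sides with the weights of the product formula is at most $CRT(h+\log T)$.

We improve (3.1) at the fixed place above $p$. Put $P_j=\varphi_j(0)$ and $t_i(z)=\kappa^{-1}(x_i(\varphi_j(z))-x_i(P_j))$ for $i\le e$. A formal map tangent to $\mathcal F$ factors through the formal leaf. So for $f\in\mathcal O_K[x]$,
$$f(\varphi_j(z))=\sum_\beta\partial^\beta f(P_j)\,t(z)^\beta/\beta! .$$
Take $\eta$ with $|\eta|=|\kappa p^2|$. On $\eta\mathbb D$ we have $|t_i|\le p^{-2}$, hence $|t^\beta/\beta!|\le p^{-|\beta|}$. Also $|\partial^\beta f(P_j)|\le1$. The identity therefore holds as a convergent one on $\eta\mathbb D$.

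Assign each $P\in\Sigma_1$ to one $j$ with $P\in\varphi_j(\eta\mathbb D)$. The row $(P,\alpha)$ is then a convergent combination of the integral rows $(\partial^{\mu}x^\gamma(P_j))_\gamma$, for $\mu\in\mathbb N^e$, with coefficients of absolute value at most $p^{T-|\mu|}$. Expand $\Delta$ multilinearly in these $R_1$ rows. In a non-zero term the $R_1$ pairs $(j,\mu)$ are distinct.

Put $\Theta=\lfloor(R_1/2J)^{1/e}\rfloor$. At most $J\Theta^e\le R_1/2$ pairs have $|\mu|<\Theta$, so the sum of the $|\mu|$ in such a term is at least $R_1\Theta/2$. At our place we may thus subtract $R_1(\Theta/2-T)\ln p$ from the right side of (3.1). The product formula gives
$$R_1(\Theta/2-T)\le CRT(h+\log T).$$
Since $\Theta\geq cT(\#\Sigma_1/J)^{1/e}-1$ and $T\le C\,\#\Sigma$, the theorem follows. ∎

## 4. Lattices

In §§4 and 5 we fix a counterexample to Theorem 1.3, in the form given by Lemma 2.1. Choose $\nu\in\{3,4\}$ prime to $p$. Choose a prime $\ell\nmid 6pm\operatorname{disc}F$ which splits completely in $F$, and a prime $\mathfrak l\mid\ell$ of $F$. Then $H=T_{\mathfrak l}A$ is free of rank two over $\mathbb Z_\ell$, with a perfect alternating form. For a $\mathbb Z_\ell$-lattice, the subscript $\mathbb Q$ means that $\ell$ is inverted.

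### 4.1. A Clifford module

Put $n=29$, $r=2^n$ and $G=2r$. Choose symmetric, pairwise anticommuting matrices $\gamma_1,\dots,\gamma_n\in M_r(\mathbb Z)$ with square $1$. For instance, take
$$\gamma_i=\begin{pmatrix}1&0\\0&-1\end{pmatrix}^{\otimes(i-1)}\otimes\begin{pmatrix}0&1\\1&0\end{pmatrix}\otimes1_2^{\otimes(n-i)} .$$
In $M_G(\mathbb Z)$ define
$$\varepsilon=\begin{pmatrix}1_r&0\\0&-1_r\end{pmatrix},\qquad e_0=\begin{pmatrix}0&1_r\\1_r&0\end{pmatrix},\qquad e_i=\begin{pmatrix}\gamma_i&0\\0&-\gamma_i\end{pmatrix}\quad(1\le i\le n).$$
These act on the symplectic lattice $S=H^G=H^r\oplus H^r$.

For $v\in\operatorname{End}(H)$, let $v^*$ be its adjugate, which is its adjoint for the alternating form. Let $[v]$ be the operator $(x,y)\mapsto(v^*y,vx)$ on $H^r\oplus H^r$. Inside $\operatorname{End}(S)$ put
$$V=\{[v]\},\qquad V'=\{[v]:\operatorname{tr}v=0\},\qquad W=\bigoplus_{i=1}^n\mathbb Z_\ell e_i,\qquad W'=\mathbb Z_\ell e_0\oplus W .$$
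Since $e_0=[1]$, the lattices $V\oplus W$ and $V'\oplus W'$ are equal. We call this lattice $x_0$.

Every $u\in x_0$ is self-adjoint and has scalar square $u^2=Q(u)$, with $Q([v])=\det v$ and $Q(e_i)=1$. The bilinear form $uu'+u'u$ is perfect on $x_0$, and both decompositions are orthogonal. The operator $\varepsilon$ anticommutes with $V$ and commutes with $W$.

Let $\mathcal G\subset\mathrm{GL}(S_{\mathbb Q})$ be generated by the scalars and by the $u\in x_{0,\mathbb Q}$ with $Q(u)\ne0$. Such a $u$ is a symplectic similitude with multiplier $Q(u)$. Conjugation by $u$ acts on $x_{0,\mathbb Q}$ as minus the reflection in $u$. For a lattice $S'\subset S_{\mathbb Q}$ put
$$x(S')=\{u\in x_{0,\mathbb Q}:uS'\subset S'\}.$$
If $u$ preserves $S$, it pairs integrally with $x_0$. So $x(S)=x_0$, and $x(gS)=gx_0g^{-1}$ for $g\in\mathcal G$.

**Lemma 4.1.** *A self-dual lattice $S'$ in the $\mathcal G$-orbit of $S$ is determined by $x(S')$.*

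*Proof.* Suppose that $g\in\mathcal G$ normalises $x_0$. As $\ell$ is odd, $\mathrm O(x_0)$ is generated by reflections in vectors of $x_0$ of unit norm [OM, §92]. In a Clifford algebra, two products of vectors which give the same product of reflections are proportional. So $g$ is a scalar times a product of vectors of $x_0$ of unit norm, and $gS=\ell^jS$ for some $j$. Thus two lattices of the orbit with the same $x$ are homothetic. If both are self-dual they are equal. ∎

### 4.2. Some self-dual lattices

Let $N=\ell^k$ with $k\geq1$. A *frame* is a linear map $\psi:V\to W$ with $Q(\psi v)=-Q(v)$. Fix an orthogonal basis $v_1,\dots,v_4$ of $V$ and put
$$a_i=v_i+\psi v_i,\qquad b_i=\frac{v_i-\psi v_i}{4Q(v_i)} .$$
These span four orthogonal hyperbolic planes, with $a_i^2=b_i^2=0$ and $a_ib_i+b_ia_i=1$. Define
$$g_\psi=N^{-2}\prod_{i=1}^4(a_ib_i+Nb_ia_i),\qquad S_\psi=g_\psi S,\qquad x_\psi=x(S_\psi).$$
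The $i$-th factor equals $(a_i+b_i)(b_i+Na_i)$. So $g_\psi$ lies in $\mathcal G$ and has multiplier $1$, and $S_\psi$ is self-dual. Conjugation by $g_\psi$ divides $a_i$ by $N$, multiplies $b_i$ by $N$, and fixes the orthogonal complement $\psi(V)^\perp$ of $\psi(V)$ in $W$. Hence
$$x_\psi=N^{-1}(1+\psi)V\ \oplus\ N(1-\psi)V\ \oplus\ \psi(V)^\perp .$$
In particular
$$x_\psi\cap V_{\mathbb Q}=NV,\qquad x_\psi\cap W_{\mathbb Q}\subset W.\tag{4.1}$$

The $a_ib_i$ are commuting idempotents of $\operatorname{End}(S)$. So $S=\bigoplus_{j=-2}^2S_j$, where $g_\psi$ acts on $S_j$ by $N^j$. Let $\mathcal X_N$ be the set of the lattices $S_\psi$. They all lie between $N^2S$ and $N^{-2}S$, so $\log\#\mathcal X_N=O(\log N)$.

**Lemma 4.2.**

1. *$\#\mathcal X_N\ge(N/\ell)^{4(n-4)}=(N/\ell)^{100}$.*
2. *Let $g_1,g_2\in\mathrm{GL}(H)$ have the same determinant. Then $(g_1,g_2)$, acting on $H^r\oplus H^r$, permutes $\mathcal X_N$.*
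3. *If $u\in\mathrm{GL}(S_{\mathbb Q})$ commutes with $\varepsilon$ and $uS_\psi=S_{\psi'}$, then $uS=S$.*
4. *Let $\mathcal N$ act on each factor of $S=H^G$ by $u_0=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$, in some basis of $H$. Then $S_\psi\cap\ker\mathcal N\subset\mathcal NS_\psi$.*

*Proof.* (1) Self-dual quadratic $\mathbb Z_\ell$-lattices are classified by their rank and the square class of their discriminant. So a frame $\psi_0$ exists. For any linear map $\beta:V\to\ell\,\psi_0(V)^\perp$, the form $Q(v)+Q(\beta v)$ is congruent to $Q$ modulo $\ell$. It therefore equals $Q(av)$ for some $a\in\mathrm{GL}(V)$, and $\psi_0a+\beta$ is a frame. This gives $(N/\ell)^{4(n-4)}$ frames which are distinct modulo $N$. If $x_\psi=x_{\psi'}$, this lattice contains $N^{-1}(\psi v-\psi'v)$ for all $v\in V$. Then $\psi\equiv\psi'\pmod N$ by (4.1).

(2) The operator $(g_1,g_2)$ preserves $S$ and commutes with $W$. Because the determinants agree, it conjugates $[v]$ to $[g_2vg_1^{-1}]$, which is an isometry $\iota$ of $V$. It therefore normalises $\mathcal G$ and carries $x_\psi$ to $x_{\psi\iota^{-1}}$. Now apply Lemma 4.1.

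(3) Conjugation by $\varepsilon$ exchanges $a_ib_i$ and $b_ia_i$, so it inverts $g_\psi$. Thus $S_\psi=\bigoplus N^iS_i$ and $\varepsilon S_\psi=\bigoplus N^{-i}S_i$. It follows that
$$S=\sum_{j=-2}^2\big(N^{-j}S_\psi\cap N^j\varepsilon S_\psi\big),$$
since the $j$-th term is $\bigoplus_iN^{|i-j|}S_i$. The map $u$ carries this expression for $\psi$ to the one for $\psi'$.

(4) Put $\mu=\operatorname{diag}(1,-1)$. Then $\mathcal N=[u_0][\mu]$, $[\mu]^2=-1$ and $\ker\mathcal N=\ker[u_0]$. By (4.1), $N[u_0]$ is primitive in the self-dual lattice $x_\psi$. So there is $w\in x_\psi$ with $N[u_0]w+wN[u_0]=1$. For $s\in S_\psi\cap\ker\mathcal N$ we obtain
$$s=N[u_0]ws=\mathcal N(-N[\mu]ws).$$
Both $N[\mu]$ and $w$ lie in $x_\psi$, so they preserve $S_\psi$. ∎

### 4.3. Counting orbits

The integral matrices $e_0,\dots,e_n$ define a representation on $F^G$ of the spin group of the sum of $n+1$ squares. Since they are symmetric, its image consists of orthogonal matrices. Let $\Gamma$ be the group of matrices in the image of $\mathrm{Spin}_{n+1}(F)$ which are integral away from $\mathfrak l$ and congruent to $1$ modulo $\nu$.

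Through $F_{\mathfrak l}=\mathbb Q_\ell$, the group $\Gamma$ maps into $\mathcal G$. It commutes with $V'$ and normalises $W'_{\mathbb Q}$.

**Lemma 4.3.** *The set $\mathcal X_N$ meets at most $CN^{3n+12}=CN^{99}$ orbits of $\Gamma$, with $C$ independent of $N$.*

*Proof.* The self-dual lattices of $W'_{\mathbb Q}$ form one orbit under $\mathrm O(W'_{\mathbb Q})$, in which the image of the spin group has finite index. By the finiteness of class numbers of algebraic groups [Bor], they form finitely many $\Gamma$-orbits.

Let $x$ be a self-dual lattice in $x_{0,\mathbb Q}$ with $x\cap V'_{\mathbb Q}=NV'$. By (4.1), this holds for every $\Gamma$-conjugate of every $x_\psi$. Put $D=x\cap W'_{\mathbb Q}$. Since $x$ is self-dual, its projections to $V'_{\mathbb Q}$ and $W'_{\mathbb Q}$ are the dual lattices $N^{-1}V'$ and $D^*$. Moreover
$$D^*/D\cong x/(NV'\oplus D)\cong N^{-1}V'/NV'\cong(\mathbb Z/N^2)^3 .$$
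Hence $y=D+ND^*$ is self-dual, and $[y:D]=N^3$. After conjugating by $\Gamma$, we may assume that $y$ lies in a fixed finite list.

We count the lattices $x$ with a given $y$. Fix a basis $v'_1,v'_2,v'_3$ of $V'$. Then $x$ is generated by $NV'$, $D$ and three vectors $N^{-1}(v'_i+w_i)$, with $w_i\in ND^*\subset y$. There are at most $N^{3(n+1)}$ choices for the $w_i$ modulo $Ny$, and these determine $D^*=y+\sum\mathbb Z_\ell N^{-1}w_i$. There are then at most $N^9$ choices for the $w_i$ modulo $ND$, and these determine $x$. We conclude by Lemma 4.1. ∎

## 5. Families of abelian varieties

### 5.1. The foliation

Put $Y=A^r\times B^r$, with the product polarisation. Let $K$ be a number field containing all conjugates of $F$, over which $A$, $B$, their polarisations, their $\mathcal O$-actions and their $\nu$-torsion points are defined. Enlarge $L$ so that it contains $K$.

Let $M/K$ be the moduli space of principally polarised abelian varieties of dimension $Gd$, with a self-adjoint $\mathcal O$-action and a symplectic level $\nu$ structure. It is smooth, and finite over the corresponding Siegel moduli space. Its complex components are quotients of $\mathbb H_G^{\,d}$, where $\mathbb H_G$ is the Siegel half space.

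The Hodge bundle is the sum of its eigenbundles $\omega_\tau$, for $\tau:F\to K$. The Kodaira–Spencer map identifies $T_M$ with $\bigoplus_\tau\operatorname{Sym}^2\omega_\tau^\vee$. Let $\mathcal F$ be the sum of the terms with $\tau\neq\sigma$. Its rank is $e=(d-1)G(G+1)/2\geq1$. Over $\mathbb C$ it is tangent to the fibres of the projection of $\mathbb H_G^{\,d}$ to its $\sigma$-factor, so it is involutive.

**Lemma 5.1.** *Let $P\in M(\overline{\mathbb Q})$ be $F$-linearly isogenous to $Y$. No algebraic curve through $P$ is everywhere tangent to $\mathcal F$.*

*Proof.* Embed $\overline{\mathbb Q}$ in $\mathbb C$ and consider the family over the normalisation of such a curve. Let $H_1$ be the rational first homology of the fibre at a point above $P$. Its complex structure is $I=(I_\tau)_\tau$. Let $\mathfrak e\subset\operatorname{End}_F(H_1)$ be the commutant of the monodromy. It is an $F$-subspace, and it is a Hodge substructure by the theorem of the fixed part [De, 4.1.2]. Tangency says that the $\sigma$-component of the period map is constant, so $I_\sigma\in\mathfrak e\otimes_{F,\sigma}\mathbb R$.

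Let $\mathfrak h\subset\mathfrak{sl}_2(F)\times\mathfrak{sl}_2(F)$ be the $F$-span of the Lie algebra of the Hodge group of $A\times B$. It is reductive and normalises $\mathfrak e$. Also $I_\tau\in\mathfrak h\otimes_{F,\tau}\mathbb R$ for every $\tau$. Both projections of $\mathfrak h$ are surjective. Otherwise one of them would be abelian, so $A$ or $B$ would have complex multiplication, and hence potentially good reduction.

Thus $\mathfrak h$ is the whole product or the graph of an isomorphism. Both components of $I_\sigma$ are non-zero, so $I_\sigma$ lies in no proper ideal of $\mathfrak h\otimes_{F,\sigma}\mathbb R$. The ideal $\mathfrak e\cap\mathfrak h$ is therefore all of $\mathfrak h$.

The monodromy then commutes with $I$. It preserves a lattice and a positive definite form, so it is finite. On a finite cover, the period map is a holomorphic map from an algebraic curve to a bounded domain. It is constant, which is a contradiction. ∎

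We next define the set $\mathcal B$ of §3. Let $\mathcal A^*$ be the minimal compactification of the Siegel moduli scheme, over the local ring of $K$ at our place above $p$ [FC, V.2.5]. It is projective, and totally degenerate points reduce to its finitely many zero-dimensional cusps. Choose an affine open subset $\operatorname{Spec}R_0$ containing these closed points. Let $f_1,\dots,f_k\in R_0$ generate the ideal of the boundary.

Let $U\subset M$ be the inverse image of $\operatorname{Spec}(R_0\otimes K)$. By Zariski's main theorem, $U$ is open and dense in an affine variety $\overline U$ which is finite over $\operatorname{Spec}(R_0\otimes K)$. Its complement is defined by the $f_i$. Fix a closed embedding of $\overline U$ in an affine space.

**Lemma 5.2.** *For each integer $c\geq1$ there is $c_0>0$ with the following property. Every totally degenerate point of $M(\overline{\mathbb Q}_p)$, whose valuation matrix $b$ has $cb^{-1}$ integral, lies in the set $\mathcal B$ defined by $c_0$.*

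*Proof.* Such a point lies above an integral point of $\operatorname{Spec}R_0$. Its coordinates are bounded, because they are integral over $R_0\otimes K$.

Choose a smooth toroidal compactification over the same base [FC, IV.5.7, IV.6.7]. Its boundary divisor is, as a set, the inverse image of the boundary of $\mathcal A^*$. So above $\operatorname{Spec}R_0$, a fixed power of its ideal is contained in $(f_1,\dots,f_k)$. It suffices to bound the valuation at our point of a local equation of this divisor.

Write $b=\sum t_ib_i$ with $t_i\ge0$, where the $b_i$ are the primitive generators of a cone of the decomposition. They are non-zero, integral, positive semi-definite matrices. In the toric coordinates of this cone, the valuation in question is $\nu^{-1}\sum t_i$. Each $\operatorname{tr}(cb^{-1}b_i)$ is a positive integer, so
$$\sum t_i\le\sum t_i\operatorname{tr}(cb^{-1}b_i)=c\,Gd .\qquad∎$$

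From now on $\mathcal B$ is the set given by Lemma 5.2 for $c=m\,|\!\operatorname{disc}F|$.

### 5.2. The Mumford family

Let $\mathcal Z$ be the set of symmetric $G\times G$ matrices $Z$ with entries in $p^2(\mathcal O\otimes\mathcal O_L)$ and with $Z_\sigma=0$. It is a free $\mathcal O_L$-module of rank $e$, stable under conjugation by $\Gamma$. Choose a basis $Z_1,\dots,Z_e$ and write $Z=\sum z_iZ_i$. This identifies $\mathcal Z$ with the set of $\mathcal O_L$-points of the unit polydisc $\mathbb D$.

On $\mathcal O^G\times\mathcal O^G$ consider the symmetric pairing
$$q_Z(a,a')=q({}^ta\,a')\,\exp\operatorname{Tr}({}^ta\,Z\,a').$$
Mumford's construction over $\mathcal O_L\langle z_1,\dots,z_e\rangle$ [FC, Chapter III] gives a principally polarised abelian scheme $\mathcal Y$ over $L\langle z_1,\dots,z_e\rangle$, with these periods and with an action of $\mathcal O$. It has the following properties.

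**(a)** Its fibre at $0$ is $A^G$. Its fibre at $Z_0=\operatorname{diag}(0_r,\delta1_r)$ is $Y$. The hypothesis $\delta_\sigma=0$ is exactly what puts $Z_0$ in $\mathcal Z$.

**(b)** Its prime-to-$p$ torsion is constant. Indeed, a point killed by an integer $j$ prime to $p$ is represented by a pair $(a,u)$ with $u^j=q_Z(a,\cdot)$. The map
$$(a,u)\mapsto\big(a,\ u\exp(j^{-1}\operatorname{Tr}({}^ta\,Z\,\cdot))\big)$$
identifies $A^G[j]$ with $\mathcal Y_Z[j]$. These identifications are compatible as $j$ varies. They respect the $\mathcal O$-action and (2.1), and they respect the Weil pairing because the base is connected. We use them to identify $T_{\mathfrak l}\mathcal Y_Z$ with $S$, and to extend a level $\nu$ structure from $A^G$ to $\mathcal Y$.

**(c)** Its Kodaira–Spencer class in the direction $\partial/\partial z_i$ is the logarithmic derivative of the period pairing [FC, III.9]. This is the form $\operatorname{Tr}({}^taZ_ia')$, whose $\sigma$-component is zero.

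**(d)** For $h\in\Gamma$ we have ${}^th=h^{-1}$, so $q_{hZh^{-1}}(ha,ha')=q_Z(a,a')$ whenever $ha,ha'\in\mathcal O^G$. Thus $h$ defines an $\mathcal O$-linear quasi-isogeny $\mathcal Y_Z\to\mathcal Y_{hZh^{-1}}$. It is an isomorphism away from $\mathfrak l$, preserves polarisations and level structures, and acts on $S_{\mathbb Q}$ by $h$.

For a frame $\psi$, replace $\mathcal Y$ by the quasi-isogenous family whose $\mathfrak l$-adic Tate module is $S_\psi$, leaving the other Tate modules unchanged. Since $S_\psi$ is self-dual, this family is principally polarised. It defines an analytic map $\varphi_\psi:\mathbb D\to M$ over $\mathbb C_p$. Put
$$P_\psi=\varphi_\psi(Z_0),\qquad\Sigma_N=\{P_\psi:\ \psi\text{ a frame}\}.$$
The points $P_\psi$ are isogenous to $Y$, so they are algebraic.

**Proposition 5.3.** *With constants independent of $N$, the following hold.*

1. *Each $\varphi_\psi$ is a leaf disc.*
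2. *$\Sigma_N$ is $G_K$-stable, and its points have height $O(\log N)$.*
3. *$\#\Sigma_N=\#\mathcal X_N$.*
4. *$\Sigma_N$ is covered by $O(N^{99})$ of the sets $\varphi_\psi(\mathcal Z)$.*

*Proof.* (1) Tangency to $\mathcal F$ follows from (c), since the Kodaira–Spencer map is compatible with isogenies.

Every fibre of $\mathcal Y$ has valuation pairing $b(a,a')=m\operatorname{Tr}({}^taa')$. View $b$ as a map $\Lambda_{\mathbb Q}\to X^\vee_{\mathbb Q}$. Then $cX^\vee\subset b\Lambda$, and $b$ is perfect at $\ell$. After trivialising $\mathbb Z_\ell(1)$, the composite
$$S\to\Lambda_{\mathfrak l}\xrightarrow{\ b\ }X^\vee_{\mathfrak l}\to S$$
given by (2.1) is an operator $\mathcal N$ as in Lemma 4.2(4).

For a fibre of the modified family, the lattices $\Lambda$ and $X^\vee$ change only at $\mathfrak l$. There they become the image of $S_\psi$ and the intersection $S_\psi\cap\ker\mathcal N$. By Lemma 4.2(4), the inclusion $cX^\vee\subset b\Lambda$ persists. Lemma 5.2 shows that $\varphi_\psi$ maps $\overline{\mathbb Q}_p$-points into $\mathcal B$. By density it maps all of $\mathbb D$ into $\mathcal B$.

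(2) Under (b), $G_K$ acts on $T_{\mathfrak l}Y=H^r\oplus H^r$ by pairs $(g_1,g_2)$, given by its actions on $T_{\mathfrak l}A$ and $T_{\mathfrak l}B$. Both determinants equal the cyclotomic character. The point $Y\in M$ is $K$-rational, so Lemma 4.2(2) gives stability.

Each $P_\psi$ is related to $Y$ by an isogeny of degree $N^{O(1)}$. Under an isogeny, the stable Faltings height increases by at most half the logarithm of the degree. An ample Weil height on $\mathcal A^*$ is bounded above by a constant times the maximum of $1$ and the Faltings height. Both facts are in [Fa]; see also [FC, V.4]. The coordinates of $\overline U$ are integral over $R_0\otimes K$, so the height bound follows.

(3) Suppose that $P_\psi=P_{\psi'}$. We obtain an $F$-linear self-quasi-isogeny $u$ of $Y$ with $uS_\psi=S_{\psi'}$. It is an isomorphism away from $\mathfrak l$, and it preserves the polarisation and the level structure. There are no non-zero $F$-linear maps between $A$ and $B$, so $u$ commutes with $\varepsilon$. By Lemma 4.2(3), $u$ is an automorphism of $Y$. An automorphism of a polarised abelian variety which is trivial on the $\nu$-torsion is the identity. Hence $S_\psi=S_{\psi'}$.

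(4) If $S_{\psi'}=hS_\psi$ with $h\in\Gamma$, then (d) gives
$$P_\psi=\varphi_{\psi'}(hZ_0h^{-1})\in\varphi_{\psi'}(\mathcal Z).$$
Choose one frame $\psi'$ for each orbit which meets $\mathcal X_N$, and apply Lemma 4.3. ∎

## 6. Non-vanishing of the $\mathcal L$-invariant

*Proof of Theorem 1.3.* Suppose that there is a counterexample, and construct $\Sigma_N$ as above. We apply Theorem 3.1 with $\Sigma=\Sigma_1=\Sigma_N$. Its hypotheses on $\Sigma$ hold by Lemma 5.1 and Proposition 5.3(2).

The compact set $\mathcal Z$ is covered by a fixed finite number of translates of $\eta\mathbb D$. A leaf disc composed with a translation of $\mathbb D$ is again a leaf disc. So Proposition 5.3(1),(4) allows us to take $J=O(N^{99})$.

By Proposition 5.3(3) and Lemma 4.2(1), $\#\Sigma_N\geq(N/\ell)^{100}$. Both the heights and $\log\#\Sigma_N$ are $O(\log N)$. Theorem 3.1 therefore gives
$$N^{1/e}=O(\log N).$$
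This is false for large powers $N$ of $\ell$. ∎

We need two observations to pass to modular forms.

**Lemma 6.1.** *Let $f$ be Steinberg at $p$, with coefficient field $E$, and let $E^+$ be the maximal totally real subfield of $E$. Over $\overline{\mathbb Q}$, the variety $A_f$ is $E$-linearly isogenous to $A_f^+\otimes_{E^+}E$. Here $A_f^+$ is totally degenerate, has dimension $[E^+:\mathbb Q]$, and carries an action of $E^+$.*

*Proof.* We may assume that $E$ is a CM field. The Rosati involution of the polarisation coming from the modular Jacobian is complex conjugation on $E$. Use this polarisation to identify $X_{\mathbb Q}$ with $\Lambda_{\mathbb Q}=Ey$. The period pairing, with values in $L^\times\otimes\mathbb Q$, is symmetric and satisfies $q(ay,a'y)=q(a\bar a'y,y)$. Hence
$$q(\bar ay,\bar a'y)=q(a'y,ay)=q(ay,a'y).$$
So $ay\mapsto\bar ay$ defines an $E$-semilinear involution in $\operatorname{End}(A_f)\otimes\mathbb Q$. Take for $A_f^+$ its fixed part. ∎

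**Lemma 6.2.** *For $j\geq1$, the restriction of $\operatorname{Sym}^{2j}\rho_f\otimes(\det\rho_f)^{-j}$ to $G_{\mathbb Q_p}$ has a unique subquotient which is an extension of the trivial character by the cyclotomic character. The ratio $\log/\operatorname{ord}$ of its class is $\mathcal L(f)$.*

*Proof.* Twisting $\rho_f$ does not change this representation. So we may take a basis on which Galois acts by $u\mapsto\chi_{\rm cyc}u$ and $v\mapsto v+q_fu$, where $q_f$ now denotes a cocycle. The graded pieces are the distinct characters $\chi_{\rm cyc}^i$ with $|i|\le j$, and consecutive ones form non-split extensions. The subquotient is spanned by $u^{j+1}v^{j-1}$ and $u^jv^j$. Its class is $j\,q_f$. ∎

*Proof of Theorem 1.2.* By Lemma 6.2, $\mathcal L(f)$ depends only on $\operatorname{ad}^0\rho_f$. So twists have the same invariant.

Conversely, suppose that $\mathcal L(f)=\mathcal L(f')$. Let $F\subset\overline{\mathbb Q}$ be the compositum of the maximal totally real subfields of the two coefficient fields, and let $\sigma$ be the inclusion. Extend the coefficients of $A_f^+$ and $A_{f'}^+$ to $F$, and call the results $A$ and $B$. Then $\mathcal L_\sigma(A)=\mathcal L(f)$ and $\mathcal L_\sigma(B)=\mathcal L(f')$. By Theorem 1.3, $A$ and $B$ are $F$-linearly isogenous.

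Taking $\sigma$-components of the Tate modules, we find that $\rho_f$ and $\rho_{f'}$ are isomorphic on an open normal subgroup $G'$ of $G_{\mathbb Q}$. A Steinberg form has no complex multiplication, so these restrictions are irreducible [Ri, §4]. Hence $\operatorname{Hom}_{G'}(\rho_f,\rho_{f'})$ is a line. The group $G_{\mathbb Q}$ acts on it by a character of finite order, and $\rho_{f'}$ is the twist of $\rho_f$ by this character. This proves (1), and (2) follows at once.

For (3), let $\tau\in\operatorname{Gal}(\overline{\mathbb Q}_p/\mathbb Q_p)$. The maps $\log$ and $\operatorname{ord}$ are defined over $\mathbb Q_p$, so $\tau\mathcal L(f)=\mathcal L(f^\tau)$. If $\tau$ fixes $\mathcal L(f)$, then $f^\tau$ is a twist of $f$ by (1), and so $\tau$ fixes $F_f$. If $\tau$ fixes $F_f$, then $\operatorname{ad}^0\rho_f$ and $\operatorname{ad}^0\rho_{f^\tau}$ are semisimple and have the same traces. They are isomorphic, and so $\tau$ fixes $\mathcal L(f)$. ∎

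### 6.1. Some examples

Call a weight two newform which is Steinberg at $p$ *unexceptional* if it is not in the one possible twist class of Theorem 1.2(2).

*Modular forms.* Let $p\geq5$, and let $f$ have trivial character and $a_p=1$. By [GS], $L_p'(f,1)=\mathcal L(f)L(f,1)/\Omega_f$. So for unexceptional $f$, the zero of $L_p(f,s)$ at $s=1$ is simple if and only if $L(f,1)\neq0$.

*Siegel forms.* Consider an ordinary Siegel eigenform of genus $g$ and weight $g+1$. Suppose that its standard representation has $\operatorname{Sym}^{2j}\rho_f\otimes(\det\rho_f)^{-j}$ as a direct summand, with $1\le j\le g$ and $f$ Steinberg at $p$. This covers every form of genus one in [Ro], and the symmetric power lifts in every genus. Greenberg's invariant is local in this situation: up to a sign convention, it is the ratio in Lemma 6.2 [Gr]. It is therefore non-zero for unexceptional $f$. Whenever the derivative formula of [Ro] or [LR] applies and its other factors are non-zero, the trivial zero has order exactly one.

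*Modular Jacobians.* Distinct newforms of squarefree level and trivial character are never twists of each other. Let $N_0$ be a squarefree multiple of $p$, and let $(q_{ij})$ be the $p$-adic period matrix of the new part of $J_0(N_0)$. The eigenvalues of $(\operatorname{ord}q_{ij})^{-1}(\log q_{ij})$ are the numbers $\mathcal L(f)$, so they are distinct, and none is shared by two such levels. In particular $(\log q_{ij})$ always has corank at most one, and it is invertible for all but at most one $N_0$.
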